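# Long-distance nonlinear stability of spinning ring solitons of the cubic-quintic nonlinear Schrödinger equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study (2+1)-dimensional ring solitons of the cubic-quintic nonlinear Schrödinger equation beyond the linear approximation. For every spin $s\ge1$ and every $p<4$, we prove that a sufficiently broad ring, given an arbitrary finite-energy perturbation of small size $\epsilon$, keeps its shape to within $O(\epsilon)$ over the distance $\epsilon^{-p}$. No spectral or non-resonance hypothesis is made. The proof also gives linear stability for every spin, and stability at all distances against perturbations with a discrete rotational symmetry.

## 1. Introduction

A spinning soliton is a self-trapped beam whose phase winds $s$ times around a dark centre. In purely self-focusing media such rings tend to split under azimuthal perturbations (see [1] for a proof at large spin). The cubic-quintic (CQ) medium is different. As the propagation constant $\kappa$ approaches its limit $3/16$, the ring becomes a wide flat-top drop with a vortex in the middle, and simulations found such rings to be robust [2].

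Towers et al. [3] computed the eigenvalues of the linearised equation and found stability windows for $s=1$ and $s=2$. They reported a persistent weak instability for $s=3$, and left open whether an exponentially small unstable eigenvalue survives inside the windows. Pego and Warchall [4] found linearly stable rings numerically for all $s\le5$, with indications that they exist for any spin. Further numerical and variational work is in [5,6].

Linear stability does not decide the fate of a ring. Broad rings have a mode of negative energy, so they are not minimisers to which the classical energy argument [7] applies. Such a mode can grow by emitting radiation [8]. Cuccagna and Maeda [9] proved orbital instability by this mechanism for vortices in an external potential, under spectral and Fermi golden rule hypotheses. Their method does not cover the translation-invariant CQ equation. Pego and Warchall had foreseen this danger and expected the lifetime to be long, but we know of no proof. A direct perturbative use of linear stability controls a perturbation of size $\epsilon$ only up to $z\sim\epsilon^{-1}$.

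In this Letter we prove that sufficiently broad rings of any spin survive up to $z=\epsilon^{-p}$, for any $p<4$. We subtract a small multiple of the angular momentum from the action. The angular momentum is not bounded in the energy space, so we truncate it both in the azimuthal index and in space. Localised conservation laws are a known device in soliton stability [10]. The main work here is to show that the truncated quantity leaks more slowly than the radiation carries off energy, even though the ring recoils.

## 2. The ring solitons

The model is
$$i\partial_zu+\Delta u+|u|^2u-|u|^4u=0,\qquad x\in\mathbb R^2.\tag{1}$$
A *ring* is a solution $\Phi e^{i\kappa z}$ with $\Phi=U(r)e^{is\theta}\in H^1$, $s\ge1$ and $0<\kappa<3/16$, whose amplitude $U>0$ rises up to some radius $R_0$ and falls beyond it.

Measuring $u$, $x$, $z$ in units of $\sqrt3/2$, $4/\sqrt3$, $16/3$ turns (1) into
$$i\partial_zu+\Delta u=g(|u|^2)u,\qquad g(n)=3n^2-4n,\tag{2}$$
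with propagation constant $\omega=16\kappa/3=1-\delta$. Equation (2) is globally well posed in $H^1$ [11]. It conserves the power $\int|u|^2$, the momentum $\int\mathrm{Im}(\bar u\nabla u)$, and the action
$$S(u)=\int|\nabla u|^2+G(|u|^2),\qquad G(n)=n(1-n)^2-\delta n.$$

We write $\langle f_1,f_2\rangle=\mathrm{Re}\int\bar f_1f_2$ and $\|\cdot\|$ for the $L^2$ product and norm, using the measure $r\,dr$ for radial functions. Also $\langle r\rangle=(1+r^2)^{1/2}$. Put
$$n=U^2,\quad V_-=G'(n),\quad V_+=G'(n)+2nG''(n),\quad L_\pm=-\partial_r^2-r^{-1}\partial_r+s^2r^{-2}+V_\pm,$$
and let $q_\pm$ be the quadratic forms of $L_\pm$. The stationary equation and its derivative are
$$L_-U=0,\qquad (L_++r^{-2})U'=2s^2U/r^3.\tag{3}$$

**Lemma 1.** *Rings exist for all $s\ge1$ and $0<\delta<1$.*

*Proof.* Following [12], minimise $\int|\nabla\Phi|^2$ over nonzero $\Phi=Ue^{is\theta}\in H^1$ with $U\ge0$ and $\int G\le0$. By scaling we may assume $\|\Phi\|=1$. A minimising sequence is then bounded in $H^1$, and radial symmetry of $U$ gives compactness in $L^4$. The constraint implies $2\int n^2\ge\omega$, so the limit is nonzero and is a minimiser. The constraint is active, since otherwise $\Phi$ would be harmonic.

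Rescaling the positive Lagrange multiplier to one gives (3), with $U>0$ and with $q_+\ge0$ on a hyperplane. By (3), the restriction of $U'$ to any maximal interval on which $U'<0$ makes $q_+$ negative. Hence there is only one such interval. ∎

Let $R>R_0$ be the radius at which $n=1/4$, and let $U_{\rm k}(t)=(1+3e^{2t})^{-1/2}$ be the one-dimensional kink.

**Lemma 2.** *Fix $s$. Every sequence of rings with $\delta\to0$ has a subsequence along which the following hold.*

- *$R\to\infty$, and $U-U_{\rm k}(\cdot-R)\to0$ uniformly on $r\ge R/4$.*
- *$U-U_\infty\to0$ uniformly on $r\le R/2$. The dark vortex $U_\infty$ solves (3) with $\delta=0$, and $U_\infty'>0$, $U_\infty(\infty)=1$.*
- *With $C$ independent of $R$,*
$$|U'|\le C\big(\langle r\rangle^{-3}+e^{(r-R)/3}\big)\ \ (r\le R),\qquad U/2\le-U'\le Ce^{(R-r)/3}\ \ (r\ge R).\tag{4}$$

*Proof.* The function $H=U'^2-G(n)$ satisfies $H'=-2U'^2/r+s^2n'/r^2$ and $H(\infty)=0$. So $H>0$ on $[R_0,\infty)$. This gives $(1-n(R_0))^2<\delta$, and also $-U'\ge U/2$ for $r\ge R$. At the maximum, $s^2/R_0^2\le-G'(n(R_0))\to0$, so $R_0\to\infty$.

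Let $r_0<R_0$ be the inner radius at which $n=1/4$, and suppose $r_0\to\infty$. On $(0,r_0)$ we have $V_-\ge1/9$, so $U\le I_s(r/3)/2I_s(r_0/3)$, where $I_s$ is the modified Bessel function. Thus $H(r_0/2)$ is exponentially small. Over $(r_0/2,R_0)$ the two terms of $H'$ contribute at most $-c/r_0$ and $C/r_0^2$. This contradicts $H(R_0)>0$, so $r_0$ is bounded.

A subsequence therefore converges in $C^2_{\rm loc}$ to a nonzero nondecreasing solution $U_\infty\le1$. The limit of $U_\infty^2$ at infinity is a zero of $G'$, hence $1/3$ or $1$. The value $1/3$ would give $(rU_\infty')'\ge s^2U_\infty/r$, which is impossible for a bounded function. The second equation in (3) shows that $U_\infty'$ has no zero.

Likewise $U(R+\cdot)$ converges to the decaying one-dimensional solution, which is $U_{\rm k}$. Since $U$ has a single hump, it is uniformly close to $1$ on $[L,R-L]$ for large $L$. This gives the uniform convergence. On that interval $V_+\ge3$, so the first bound in (4) follows from (3) by the maximum principle. The last bound follows from the exponential decay of $U$ and the equation. ∎

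## 3. Stability

**Theorem.** *For every $s\ge1$ and $p<4$ there is $\kappa_0<3/16$ such that each ring of spin $s$ with $\kappa_0<\kappa<3/16$ has the following property. There are $C,\epsilon_0>0$ such that any solution of (1) with $\|u(0)-\Phi\|_{H^1}\le\epsilon\le\epsilon_0$ satisfies*
$$\inf_{\gamma\in\mathbb R,\ y\in\mathbb R^2}\|u(z)-e^{i\gamma}\Phi(\cdot-y)\|_{H^1}\le C\epsilon\qquad\text{for }0\le z\le\epsilon^{-p}.\tag{5}$$
*If $e^{-is\theta}u(0)$ is invariant under a rotation through $2\pi/l$ for some integer $l\ge2$, then (5) holds for all $z$. The linearised equation has no exponentially growing solution.*

We work with (2), since the rescaling is absorbed by a slight increase of $p$. Arguing by contradiction, it is enough to treat the late members of a subsequence as in Lemma 2. In Sections 3.1 and 3.2, the constants $c,C>0$ are independent of $R$, and $o(1)$ refers to $R\to\infty$.

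Expand $S(\Phi+w)=S(\Phi)+Q(w)+O(\|w\|_{H^1}^3)$. We label azimuthal harmonics by the eigenvalue $J$ of $\hat J=-i\partial_\theta-s$. For $J\ge1$ and $w=e^{is\theta}(a\cos J\theta-ib\sin J\theta)$ with real $a(r),b(r)$,
$$Q(w)=\pi Q_J(a,b),\qquad\langle\hat Jw,w\rangle=-2\pi J\langle a,b\rangle,$$
$$Q_J(a,b)=q_+(a)+q_-(b)+\int_0^\infty\big[J^2(a^2+b^2)-4sJab\big]\frac{dr}r.$$
The harmonics $\pm J$ consist of this family and its rotation through $\pi/2J$. Both forms are diagonal in this decomposition.

For $w=e^{is\theta}(a+ib)$ we have $Q=2\pi[q_+(a)+q_-(b)]$, where $q_-(b)=\int n\,[(b/U)']^2r\,dr\ge0$. The translation mode $\mathbf t=(U',sU/r)$ lies in the kernel of $Q_1$. Functions vanishing near the origin are dense in $H^1(\mathbb R^2)$, so we may compute with them.

### 3.1. The dark vortex

We begin with the limiting core. Let $\ell(a)=\int_1^2a\,dr$.

**Lemma 3.** *For $U=U_\infty$, $\delta=0$ and compactly supported $a,b$,*
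$$q_+(a)\ge c\|a\|^2,\qquad Q_J(a,b)\ge c\int\big(a^2+J^2\langle r\rangle^{-2}b^2\big)r\,dr.$$
*The second bound holds for all $J\ge2$, and for $J=1$ if $\ell(a)=0$.*

*Proof.* In this proof $G=G(n(r))$, primes are radial derivatives, and
$$A=U'^2,\quad B=\frac{s^2n}{r^2},\quad E=G-A,\quad\mu=\frac{s^2n'}{r^2},\quad h=\frac{rU'}U,\quad\tau=\frac h{s^2},\quad\sigma=1-n.$$
With $I(r)=2s^{-2}\int_0^rtG\,dt$, equation (3) gives
$$E'=\mu(\tau-1),\qquad E=\frac{s^2}{r^2}(I-n),\qquad rh'=s^2-h^2+r^2\sigma(1-3n).\tag{6}$$
By (4) and (3), $U'$ and $U''$ are $O(r^{-3})$ and $\sigma=O(r^{-2})$. Hence $I(\infty)=1$. On the set $\mathcal O=\{E>0\}$,
$$\tau<r\sigma/s^2<I'/n'.\tag{7}$$

*Step 1: $\tau<2$ everywhere.* Let $r$ belong to a component $(r_a,r_b)$ of $\mathcal O$, and put $n_b=n(r_b)=I(r_b)$. By (7),
$$n_b-n>n_b-I\ge\frac r{s^2}\int_n^{n_b}(1-t)\,dt\ge\frac{r\sigma}{2s^2}(n_b-n).$$
So $\tau<2$ on $\mathcal O$.

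Now $h(0)=s$. Suppose that $h$ first reaches $2s^2$ at $r$. There $h'\ge0$, so $r^2\sigma^2>4s^4-s^2$. Also $n(t)\ge n(r)(t/r)^{4s^2}$ for $t<r$. Hence
$$I\ge\frac{nr^2\sigma^2}{s^2(2s^2+1)}>n.$$
This puts $r$ in $\mathcal O$, a contradiction.

It follows that $L_+U'=(2s^2-h)U/r^3>0$. Thus $L_+$ has a strict positive supersolution. Since $V_+\to4$, the bound for $q_+$ follows, and with it the bound for $J\ge4s$.

*Step 2: reduction.* At infinity $V_+\to4$ and $s^2r^{-2}+V_-=O(r^{-3})$. So each remaining $Q_J$ is a compact perturbation of the square of a norm equivalent to
$$\Big(\|\nabla w\|^2+\int(a^2+\langle r\rangle^{-2}b^2)\,r\,dr\Big)^{1/2}.$$
It suffices to show that $Q_J\ge0$ and to identify its null vectors in the completion. The lower bounds below pass to the completion by Fatou's lemma.

Put $k=J-1$ and $(a_*,b_*)=r^{-k}\mathbf t$. By (3),
$$(L_++J^2r^{-2})a_*-2sJr^{-2}b_*=2kr^{-k-1}V_-U,\qquad(L_-+J^2r^{-2})b_*=2sJr^{-2}a_*.$$
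Substitute $(a,b)=(\phi a_*,\psi b_*)$, as is customary for Ginzburg–Landau vortices [13]. This gives
$$Q_J=\int r^{-2k}\big[rA\phi'^2+rB\psi'^2+J\mu(\phi-\psi)^2+kG'\phi^2\big]dr.\tag{8}$$
So $Q_1\ge0$, with kernel spanned by $\mathbf t$, on which $\ell\ne0$. For $J\ge\max(2,2s-1)$ we have $Q_J\ge Q_1+2sk\int(a-b)^2dr/r$, which is strictly positive. There remain the cases $2\le J\le2s-2$.

*Step 3: an auxiliary function.* Let $\nu=1/(2J+2)$, so that $\nu\le1/6$ and $1/(\nu s^2)\le3/2$. On each component of $\mathcal O$ define
$$F(r)=\max_{r_a\le t\le r}\int_t^r\mu\,[(1-\nu)\tau-1],\qquad Y=E-F,$$
and set $Y=0$ off $\mathcal O$. Then $0\le F\le E$. Almost everywhere on $\mathcal O$ we have $Y'=\xi\mu$ with $-1<\xi\le\nu\tau$. Indeed, $\xi=\nu\tau$ where $F>0$, while $\xi=\tau-1$ and $(1-\nu)\tau\le1$ where $F=0$. We claim that
$$\sqrt3F\le A,\qquad JY\le2B\qquad\text{on }\mathcal O.\tag{9}$$

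By (7), $E'\le\sigma^2n'/4s^2$ on $\mathcal O$. Hence
$$E\le\frac{1+\sigma+\sigma^2}{12s^2\sigma^2}\,G.\tag{10}$$
For $\sigma\ge1/3$ this gives $E\le13G/48$, which implies the first claim.

Next let $\sigma<1/3$ and $F(r)>0$. Let $t$ be the maximiser and $\sigma_t=\sigma(t)$. Then $(1-\nu)r(\sigma+\sigma_t)>2s^2$. Otherwise $[(1-\nu)\tilde r\tilde\sigma-s^2]/\tilde r^2$ would increase on $0<\tilde r\le r$ for each $\tilde\sigma\le\sigma_t$, and (7) would give
$$F\le r^{-2}\int_\sigma^{\sigma_t}[(1-\nu)r\tilde\sigma-s^2]\,d\tilde\sigma\le0.$$
Also $E\le s^2\sigma/r^2$, so $F\le(1-\nu)E-\nu\int_t^r\mu\le s^2(\sigma-\nu\sigma_t)/r^2$. Put $\alpha_0=1+\sqrt3$. The inequality of arithmetic and geometric means, together with $\sigma+\sigma_t<4/3$, gives
$$\sqrt3F+E\le\frac{(1-\nu)^2(\sigma+\sigma_t)^2}{4s^2}(\alpha_0\sigma-\sqrt3\nu\sigma_t)\le\frac{(\sigma+\sigma_t)\alpha_0^2\sigma^2}{16\sqrt3\,\nu s^2}<0.54\,\sigma^2<G.$$
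This proves the first claim.

For $\sigma\le1/s$ the second claim follows from $Y\le E\le s^2\sigma/r^2$. For $\sigma>1/s$, note that $r>s^2$ on $\mathcal O$ by (6) and (7), and that $E\le7G/48$ by (10). So $3/2<r\sigma\sqrt{A/G}=h<2s^2$, and
$$(2B-JY)'\ge\mu\,(2-2/h-h/2s^2)>0.$$
Since $Y(r_a)=0$, (9) follows.

*Step 4: positivity.* Put $\Theta=G-Y$ and $Z=JkY$. Subtract the derivative of $r^{-2k}(k\Theta\phi^2+Z\psi^2)$ from the integrand in (8), and complete the squares in $\phi'$ and $\psi'$. The term $Z(2k-Z/B)\psi^2/r$ is nonnegative by (9), and we drop it. This leaves
$$Q_J\ge\int r^{-2k}\mu\,\big[J(\phi-\psi)^2+(k\xi+k^2m)\phi^2-Jk\xi\psi^2\big]dr,\qquad m=\frac{\Theta(2A-\Theta)}{r\mu A}.$$
The determinant of the bracket is $Jk^2[m(1-k\xi)-\xi(1+\xi)]$.

Off $\mathcal O$ we have $\xi=0$ and $m>0$. On $\mathcal O$ we have $m=\frac\tau2(1-F^2/A^2)\ge\tau/3$ and $1-k\xi>4\nu$. If $\xi>0$, then $\xi(1+\xi)\le\nu\tau(1+2\nu)\le4\nu\tau/3$. So the bracket is positive definite almost everywhere. ∎

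### 3.2. The energy of a broad ring

Fix a smooth nonincreasing $\chi$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. The function $\zeta=-[1-\chi(4r/R)]U'$ describes a displacement of the outer edge. With $e=(L_++r^{-2})\zeta$, Lemma 2 and (3) give
$$\|\zeta\|^2\sim R/4,\qquad\langle\zeta,U\rangle\sim R/2,\qquad\|e\|+|\langle e,\zeta\rangle|\le CR^{-2}.\tag{11}$$
Write $a=\alpha\zeta+a^\perp$ with $\langle a^\perp,\zeta\rangle=0$. Then
$$q_+(a^\perp)\ge c\|a^\perp\|^2.\tag{12}$$
To see this, use the localisation formula $q_+(a)=\sum_iq_+(\chi_ia)-\sum_i\|\chi_i'a\|^2$, where $\chi_1^2+\chi_2^2=1$ and the cutoffs vary on $[R/4,R/2]$. Lemma 3 handles the inner piece. After multiplication by $r^{1/2}$, the outer piece is governed, up to $o(1)$, by the one-dimensional linearisation about the kink. That operator has the nodeless null function $U_{\rm k}'$ and a gap above it. The outer piece is asymptotically orthogonal to this null function, which proves (12).

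For the phase component,
$$q_-(b)+\int b^2\frac{dr}r\ge\frac cR\int\min(1,e^{(r-R)/3})\,b^2r\,dr.\tag{13}$$
Indeed, $n\ge1/4$ on $[R/2,R]$, so the left side controls the maximum of $(b/U)^2$ there. For $r\ge R$ we have $(rn)'\le-rn/2$, and integration by parts gives $\int_R^\infty b^2r\,dr\le CR\,(b/U)^2(R)+Cq_-(b)$. For $r\le R/2$ the bound is immediate.

Define
$$\|(a,b)\|_J^2=\|a^\perp\|^2+\frac{J^2\alpha^2}R+\int\Big[\frac{J^2}{\langle r\rangle^2}+\frac{\min(1,e^{(r-R)/3})}R\Big]b^2r\,dr.$$
By (4),
$$\int|\zeta b|\,r\,dr\le CR\|(a,b)\|_J,\qquad\|b\|\le C(R/J+R^{1/2})\|(a,b)\|_J.\tag{14}$$

**Lemma 4.** *$Q_J(a,b)\ge c\|(a,b)\|_J^2$ for $2\le J\le4R$. The same holds for $J=1$ if $\alpha=\ell(a)=0$.*

*Proof.* Localise with cutoffs that vary logarithmically on $[L,L^2]$. The error is at most $C(\log L)^{-2}\|(a,b)\|_J^2$. For fixed $L$ and large $R$, Lemma 3 bounds the inner piece, with a constant independent of $L$.

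For the outer piece, (11) and (12) give
$$q_+(a)+\int a^2\frac{dr}r\ge c\|a^\perp\|^2-\frac{C\alpha^2}{R^2},\qquad\frac{\alpha^2}R\le C\int a^2\frac{dr}r+\frac C{R^2}\|a^\perp\|^2.$$
Together with (13), these bound the diagonal terms of $Q_J$ below by $c\|(a,b)\|_J^2$. By (14), the cross term is at most $C(L^{-1}+R^{-1/2})\|(a,b)\|_J^2$. Choose $L$ large, and then $R$ large. ∎

The restriction for $J=1$ is essential. The core displacement $\mathbf t_0=\mathbf t+(\zeta,0)$ has $Q_1(\mathbf t_0)=\langle e,\zeta\rangle\sim-s^2/R^2$. To compensate for this negative energy, put
$$\Omega=R^{-15/8},\qquad N=\lfloor R^{7/4}\rfloor,\qquad f(J)=J\,1_{|J|\le N},\qquad\mathcal J=f(\hat J).$$
Let $\varphi_1,\dots,\varphi_6$ be the functions $\Phi$, $i\Phi$, $x_j\Phi$, $i\partial_j\Phi$ $(j=1,2)$.

**Proposition 5.** *For large $R$ there are $c_R,C_R>0$ such that*
$$Q(w)-\Omega\langle\mathcal Jw,w\rangle\ge c_R\|w\|_{H^1}^2-C_R\sum_i\langle w,\varphi_i\rangle^2.\tag{15}$$

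*Proof.* Since $\Omega N\to0$, the form is a compact perturbation of a positive definite one. It suffices to show that it is positive for nonzero $w$ orthogonal to all $\varphi_i$. We check this in each harmonic.

For $J=0$, the form $q_-$ vanishes only on multiples of $U$. The condition $\langle a,U\rangle=0$ gives $|\alpha|\le C\|a^\perp\|$, so $q_+(a)\ge c\|a^\perp\|^2$ by (11) and (12).

For $2\le J\le4R$, (14) gives $2\Omega J|\langle a,b\rangle|\le C\Omega R^{3/2}\|(a,b)\|_J^2$, which Lemma 4 absorbs.

For $J>4R$ we have $(J-s)^2r^{-2}+V_\pm\ge1/2$, and this dominates $\Omega N$.

For $J=1$, write $(a,b)=\lambda_1\mathbf t+\lambda_0\mathbf t_0+\mathbf r$, where $\mathbf r$ has $\alpha=\ell=0$. Orthogonality to $i\partial_2\Phi$ reads $\langle a,sU/r\rangle+\langle b,U'\rangle=0$. Since $\langle U',sU/r\rangle=0$, the form $Q_1+2\Omega\langle a,b\rangle$ is unchanged when $\lambda_1\mathbf t$ is dropped.

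The product of the two components of $\mathbf t_0$ integrates to $s/2+o(1)$. Also $Q_1(\mathbf t_0,\mathbf r)=Q_1((\zeta,0),\mathbf r)$. By (11), (14) and Lemma 4, the form is at least
$$\big(\tfrac12s\Omega-CR^{-2}\big)\lambda_0^2-C(R^{-1}+\Omega\log R)|\lambda_0|\,\|\mathbf r\|_1+(c-C\Omega R)\|\mathbf r\|_1^2.$$
This is positive unless $(a,b)=\lambda_1\mathbf t$. Orthogonality to $x_1\Phi$ excludes that case. ∎

The last two assertions of the Theorem now follow.

For symmetric data the harmonics $J=\pm1$ are absent, so (15) holds with $\Omega=0$. Conservation of $S$ and of the power gives (5) for all $z$ by the standard argument [7].

The linearised flow conserves the left side of (15), as well as $\langle w,\Phi\rangle$ and $\langle w,i\partial_j\Phi\rangle$. The products $\langle w,x_j\Phi\rangle$ grow at most linearly. So $w$ grows at most linearly modulo the kernel element $i\Phi$, and at most quadratically in all.

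### 3.3. The radiation

Fix $2\le p<4$ and a ring with $R$ large in terms of $s$ and $p$. A Galilean boost of size $O(\epsilon)$ lets us assume that the momentum is zero. While $u$ stays near the orbit of $\Phi$, the implicit function theorem gives $C^1$ functions $\gamma(z),y(z)$ with
$$u(z,x+y)=e^{i\gamma}\Psi(z,x),\qquad\Psi=\Phi+w,\qquad\langle w,i\Phi\rangle=\langle w,x_j\Phi\rangle=0.$$
In the moving frame,
$$i\partial_z\Psi+\Delta\Psi=g(|\Psi|^2)\Psi+\dot\gamma\Psi+i\dot y\cdot\nabla\Psi.\tag{16}$$
Assume that
$$\|w\|_{H^1}\le K\epsilon\quad\text{on }[0,T],\qquad T\le\epsilon^{-p}.\tag{17}$$
We shall improve this bound.

From now on, $\lesssim$ hides constants that may depend on the ring, $p$ and $K$, and $o(\cdot)$ refers to $\epsilon\to0$. The constants $C_0,C_1$ are absolute. Put
$$\rho=\epsilon^{-p/2},\qquad\vartheta=\epsilon^2\rho,$$
so that $T\le\rho^2$ and $\epsilon\le\vartheta\to0$. Fix $q\ge8$ with $\rho^{4/q}\le\vartheta^{-1/2}$.

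Differentiating the orthogonality conditions gives $|\dot\gamma-\omega|\lesssim\epsilon$. In the equation for $\dot y$, the only term linear in $w$ is a multiple of $\langle w,i\nabla\Phi\rangle$. This is $O(\epsilon^2)$ because the momentum vanishes. Hence
$$|\dot y|\lesssim\epsilon^2,\qquad|y|\lesssim\vartheta\rho\ll\rho.\tag{18}$$
Below, $|x|$ refers to the fixed frame, while $r$ and the harmonics refer to the moving frame.

We use four standard tools.

1. *Strichartz estimates* [11]. The free flow maps $L^2$ into $L^j_zL^l_x$ for $1/j+1/l=1/2$ and $2\le l<\infty$, and the corresponding Duhamel estimates hold.

2. *Local smoothing* [14]. For $\varphi\in C_c^\infty$,
$$\int_{|z|\le\rho^2}\Big(\|\varphi(x/\rho)|\nabla|^{1/2}e^{iz\Delta}v\|^2+\|\varphi(x/\rho)e^{iz\Delta}v\|^2_{\dot H^{1/2}}\Big)dz\le C\rho\|v\|^2.\tag{19}$$
By the Christ–Kiselev lemma [15], (19) may be combined with the dual of a Strichartz estimate in a Duhamel integral, and vice versa.

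3. *The Morawetz identity* [11]. If $i\partial_zv+\Delta v=\mathcal F$ and $X=m(r)x/r$, then
$$\frac d{dz}\int X\cdot\mathrm{Im}(\bar v\nabla v)=2\int\Big(m'|\partial_rv|^2+\frac m{r^3}|\partial_\theta v|^2\Big)-\frac12\int|v|^2\Delta\,\mathrm{div}X+\langle\mathcal F,\,2X\cdot\nabla v+v\,\mathrm{div}X\rangle.\tag{20}$$
It extends to $H^1$ solutions by regularisation.

4. *Multipliers.* Multiplication by $\varphi(x/\rho)$ is bounded on $\dot H^{1/2}(\mathbb R^2)$, uniformly in $\rho$ and under translations. Consequently
$$\Big|\int\varphi(x/\rho)\,\bar v_1\nabla v_2\Big|\le C_\varphi\|v_1\|_{\dot H^{1/2}}\|v_2\|_{\dot H^{1/2}}.\tag{21}$$

Let $\mathcal E=\sup_{z\le T}\|w\|_{L^2(r\ge\rho/32)}$ and $u_e=[1-\chi(16|x|/\rho)]u$. Fix a smooth $\varphi$, supported in $1/2\le|x|\le4$ and equal to $1$ on $3/4\le|x|\le3$.

**Lemma 6 (the exterior field).**
$$\int_0^T\|\nabla u\|^2_{L^2(\rho/16\le|x|\le16\rho)}dz\lesssim\rho\epsilon^2,\tag{22}$$
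$$\|u_e\|_{L^4_{z,x}}\lesssim\rho^{1/4}\epsilon,\qquad\|g(|u_e|^2)u_e\|_{L^{4/3}_{z,x}}\lesssim\rho^{3/4}\epsilon^3,\tag{23}$$
$$\int_0^T\|\varphi(x/\rho)u\|^2_{\dot H^{1/2}}dz\le C_0\rho\,\big(\mathcal E^2+o(\epsilon^2)\big).\tag{24}$$

*Proof.* By (18), the $H^1$ norm of $u$ on $|x|\ge\rho/40$ is $O(\epsilon)$. Apply (20) to $u$ with $m=m_0(|x|/\rho)$. Here $m_0$ is nondecreasing, vanishes below $1/32$, has $m_0'>0$ on $[1/16,16]$, and is eventually constant. The nonlinear term is $\int(2|u|^6-2|u|^4)\,\mathrm{div}X$. The errors total $O(T\rho^{-3}\epsilon^2+T\rho^{-1}\epsilon^4)=o(\epsilon^2)$, which proves (22).

Next, $i\partial_zu_e+\Delta u_e=g(|u|^2)u_e+\mathcal F$, where $\mathcal F$ is supported in $\rho/16\le|x|\le\rho/8$. By (22), $\|\mathcal F\|_{L^2_{z,x}}\lesssim\rho^{-1/2}\epsilon$. On the support of $u_e$, the $L^2_{z,x}$ norm of $g(|u|^2)$ is $O(\vartheta)$. Use Bernstein's inequality at frequencies below $\lambda$, and the Strichartz estimates with (19) above $\lambda$:
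$$\|u_e\|_{L^4_{z,x}}\lesssim(\rho\lambda)^{1/2}\epsilon+\epsilon+\lambda^{-1/2}\epsilon+\vartheta\|u_e\|_{L^4_{z,x}}.$$
Taking $\lambda=\rho^{-1/2}$ gives the first bound in (23). The second follows from the Gagliardo–Nirenberg inequality $\|v\|_{L^{20/3}}^5\le C\|v\|_{L^4}^3\|\nabla v\|^2$.

For (24) we use a multiplier of order zero, as in [16]. Rescale $u_e$ to $\rho\,u_e(\rho^2z,\rho x)$. This preserves the $L^2_x$ and $L^4_{z,x}$ norms and makes the $z$-interval at most one unit long. Let $\beta=1-\chi(4|x|)$, and let
$$\mathcal B=\beta\,\mathrm{Op}\Big(\frac{x\cdot\xi}{\langle x\rangle\langle\xi\rangle}\Big)\beta$$
in the Weyl quantisation. The operator $\mathcal B$ is bounded on $L^2$ and $L^4$, and it annihilates the rescaled $\mathcal F$.

The principal symbol of $i[-\Delta,\mathcal B]$ is at least $2\beta^2|\xi|^2\langle x\rangle^{-3}\langle\xi\rangle^{-1}$. The sharp Gårding inequality [17] states that a nonnegative symbol of order one gives an operator bounded below on $L^2$. It yields
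$$\langle i[-\Delta,\mathcal B]v,v\rangle\ge c\|\varphi v\|^2_{H^{1/2}}-C\|v\|^2$$
with absolute constants. Now integrate the derivative of $\langle\mathcal Bu_e,u_e\rangle$. We have $\|u_e\|\le\mathcal E+o(\epsilon)$, and by (23) the nonlinear term is $O(\rho\epsilon^4)=o(\epsilon^2)$. Scaling back gives (24). ∎

Let $\Pi_M$ be the projection onto $|J|>M$. It commutes with radial multipliers and with $|\nabla|$, and it is bounded on every $L^l$. For $v=\Pi_Mw$ define
$$d_M(z)^2=\int_{r\le8\rho}\big[(\rho^{-1}+\langle r\rangle^{-3})|\nabla v|^2+\langle r\rangle^{-3}|v|^2\big],\qquad D_M^2=\int_0^Td_M^2\,dz.$$
For $M>s$, the function $v$ has zero mean on circles. The Sobolev and Poincaré inequalities then give
$$\|\langle r\rangle^{-3/2}v\|_{L^l(r\le8\rho)}\lesssim d_M\quad(2\le l<\infty),\qquad\|v\|_{L^q(r\le8\rho)}\lesssim\rho^{1/2+2/q}d_M.\tag{25}$$

**Lemma 7 (high harmonics).** *$D_M\lesssim\epsilon$ for $M\ge N/10$.*

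*Proof.* By (16), $v=\Pi_Mw$ solves $i\partial_zv+\Delta v=\mathcal F$ with
$$\mathcal F=(\dot\gamma+V_1)v+V_2e^{2is\theta}\bar v+i\dot y\cdot\Pi_M\nabla w+\Pi_M\mathcal R(w).$$
Here $V_2=ng'(n)$, $V_1=g(n)+V_2$, and $\mathcal R$ collects the terms at least quadratic in $w$.

Apply (20) with $m=(r/\langle r\rangle+r/\rho)\,\chi(r/4\rho)$. The potentials contribute
$$-\int m\,\big[V_1'|v|^2+V_2'\,\mathrm{Re}(e^{-2is\theta}v^2)\big].$$
By (4), $|V_i'|\le CR^3\langle r\rangle^{-3}$, and on $r\le4\rho$ we have $|\Delta\,\mathrm{div}X|\le C\langle r\rangle^{-3}$. The angular term in (20) is at least $2(M-s)^2\int mr^{-3}|v|^2$ on that disc. It dominates both contributions when $M\ge M_0=CR^{3/2}$, with $C$ independent of $R$.

The positive terms therefore control the part of $d_M^2$ in $r\le4\rho$. By (22), the annulus $4\rho\le r\le8\rho$ contributes $O(\epsilon^2)$ to the $z$-integral. So do the endpoints $z=0,T$.

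Put $v_*=\Pi_{M/5}w$. Since $\nabla$ shifts $J$ by one, the drift term is $O(\vartheta\,d_{M/5}d_M)$. Since $\mathcal R$ has degree five, $\Pi_M\mathcal R(w-v_*)=0$. With $\varpi=|w|+|v_*|$,
$$|\mathcal R(w)-\mathcal R(w-v_*)|\lesssim(U\varpi+\varpi^2+\varpi^4)|v_*|,\qquad\|\varpi\|_{L^l}\lesssim\epsilon\quad(2\le l<\infty).$$
By Hölder's inequality and (25), the nonlinear term is $O\big((\epsilon+\vartheta\rho^{2/q})\,d_{M/5}d_M\big)$. Therefore
$$D_M\lesssim\epsilon+\vartheta^{3/4}D_{M/5}\qquad(M\ge M_0).$$
Trivially $D_M\lesssim\rho\epsilon$. Iterate $j$ times, where $j$ depends only on $p$ and $\vartheta^{3j/4}\rho\le1$. This gives $D_M\lesssim\epsilon$ for $M\ge5^jM_0$. For large $R$ we have $5^jM_0\le N/10$. ∎

The recoil requires one further estimate, with half a derivative.

**Lemma 8.** *$\displaystyle\int_0^T\|\chi(r/2\rho)\,\Pi_{N-2}w\|^2_{\dot H^{1/2}}dz=o(1)$.*

*Proof.* Let $\mathcal N=g(|\Psi|^2)\Psi$. Split $u=u^\flat+u^\sharp$ by Duhamel's formula for the free equation. The part $u^\flat$ has initial value $1_{r\le4\rho}\Phi$ and source $1_{r\le4\rho}(1-\Pi_{N/2})\mathcal N$, both transferred to the fixed frame. Correspondingly write $\chi(r/2\rho)\Pi_{N-2}w=w^\flat+w^\sharp$.

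The part $u^\sharp$ has initial value $O(\epsilon)$ in $L^2$. Its source in $r>4\rho$ is $O(\epsilon)$ in $L^{4/3}_{z,x}$, by (23). Its remaining source is $1_{r\le4\rho}\Pi_{N/2}\mathcal N$.

Take $v_*=\Pi_{N/10}w$. As in Lemma 7, this source is the projection of a function bounded by a multiple of $(U+\varpi^2+\varpi^4)|v_*|$. By (25) and Lemma 7, it is $O(\epsilon)$ in $L^2_zL^{q'}_x$. In the dual Strichartz norm it is therefore $O(T^{1/q}\epsilon)=O(\vartheta^{-1/4}\epsilon)$. Now (19) gives
$$\int_0^T\|w^\sharp\|^2_{\dot H^{1/2}}dz\lesssim\rho\epsilon^2\vartheta^{-1/2}=\vartheta^{1/2}.$$

In the moving frame, the free propagator from $z'$ to $z$ is, up to a phase,
$$e^{i\mathbf v\cdot x/2}\,e^{i(z-z')\Delta}\,e^{-i\mathbf v\cdot x/2},\qquad\mathbf v=\frac{y(z)-y(z')}{z-z'}.$$
The middle factor preserves $J$. On $r\le4\rho$, (18) gives $|\mathbf v\cdot x|\lesssim\vartheta$. Replace the outer factors by their Taylor polynomials of degree less than $j=\lfloor N/5\rfloor$. These polynomials together shift $J$ by less than $2N/5$, so they cannot connect $|J|\le N/2$ with $|J|>N-2$. Only the Taylor remainders contribute. Since $\|\mathcal N\|\lesssim1$, we get $\|w^\flat\|\lesssim\rho^2\vartheta^j$.

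Finally, splitting at frequency $\rho^2$ gives
$$\|w^\flat+w^\sharp\|_{\dot H^{1/2}}\lesssim\|w^\sharp\|_{\dot H^{1/2}}+\rho\|w^\flat\|+\rho^{-1}\|w\|_{H^1}.$$
The integral in the lemma is thus $O(\vartheta^{1/2}+\rho^8\vartheta^{2j}+\epsilon^2)$. This is $o(1)$ for large $R$. ∎

### 3.4. The balance of angular momentum

From here on $\chi$ stands for $\chi(r/\rho)$. Define
$$\Lambda=\langle\chi\mathcal J\Psi,\Psi\rangle=\langle\chi\mathcal Jw,w\rangle.$$

**Proposition 9.** *$|\Lambda(z)-\Lambda(0)|\le C_1N\mathcal E^2+o(\epsilon^2)$ on $[0,T]$.*

*Proof.* Write $\partial=\dot y\cdot\nabla$. By (16),
$$\dot\Lambda=2\int(\partial_r\chi)\,\mathrm{Im}(\overline{\mathcal J\Psi}\,\partial_r\Psi)+2\int\chi\,\mathrm{Im}\big(\overline{\mathcal J\Psi}\,g(|\Psi|^2)\Psi\big)+\langle[\chi\mathcal J,\partial]\Psi,\Psi\rangle.$$
We estimate the three terms in turn.

*Flux.* The operator $\mathcal J$ has norm $N$ on $\dot H^{1/2}$ and commutes with radial cutoffs. By (18), (21) and (24), the $z$-integral of the first term is at most $C_1N\mathcal E^2+o(\epsilon^2)$.

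*Nonlinearity.* Expand the second term in harmonics and symmetrise. Each product of four or six harmonics is then multiplied by $\sum\pm f(J_i)$, subject to $\sum\pm J_i=0$. This coefficient vanishes if all $|J_i|\le N$. Since $f$ is odd, it also vanishes if at most two of the $J_i$ are nonzero.

Put $v=\Pi_{N/5}w$. Every surviving term contains two factors $v$ and at least one further factor $v$ or $w-v$. The operator $\mathcal J$ is bounded on every $L^l$. By Hölder's inequality and (25), the second term is $O\big((\epsilon+\vartheta\rho^{4/q})\,d_{N/5}^2\big)$. Its integral is $o(\epsilon^2)$ by Lemma 7.

*Recoil.* We have $[\chi\mathcal J,\partial]=-(\partial\chi)\mathcal J+\chi[\mathcal J,\partial]$. The first part contributes $O(T\epsilon^4/\rho)=o(\epsilon^2)$.

Write $\partial=\partial_++\partial_-$, where $\partial_\pm$ shifts $J$ by $\pm1$. Then
$$[\mathcal J,\partial]=[\hat J,\partial]+\sum_\pm\partial_\pm k_\pm(\hat J),\qquad k_\pm(J)=f(J\pm1)-f(J)\mp1.$$
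The multipliers $k_\pm$ are bounded and vanish for $|J|<N$. By (18), (21) and Lemma 8, they contribute $o(\epsilon^2)$.

The remaining term is $-\dot y\times\mathbf P$, where $\mathbf P=\int\chi\,\mathrm{Im}(\bar\Psi\nabla\Psi)$. Since the total momentum is zero, $|\mathbf P|\lesssim\epsilon^2$. This bound alone is not enough, and we use the fact that $\dot y$ is nearly parallel to $\mathbf P$.

Let $\mathbf C=\int\chi\,x|\Psi|^2$. The orthogonality conditions give $|\mathbf C|\lesssim\rho\epsilon^2=\vartheta$. If $\mathcal M$ is the conserved power, the continuity equation gives
$$\mathcal M\dot y=2\mathbf P-\dot{\mathbf C}+\mathbf e,\qquad|\mathbf e|\lesssim\epsilon^4+\|\varphi(x/\rho)u\|^2_{\dot H^{1/2}}.$$
By (24), $\int_0^T|\mathbf e|\,dz\lesssim\vartheta$. The local conservation law for momentum gives
$$|\dot{\mathbf P}|\lesssim\rho^{-1}\big(\|\nabla\Psi\|^2_{L^2(\rho\le r\le2\rho)}+\rho^{-2}\epsilon^2+\epsilon^4\big),$$
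so $\int_0^T|\dot{\mathbf P}|\,dz\lesssim\epsilon^2$ by (22). Integrating by parts,
$$\mathcal M\int_0^z\dot y\times\mathbf P=-[\mathbf C\times\mathbf P]_0^z+\int_0^z\big(\mathbf C\times\dot{\mathbf P}+\mathbf e\times\mathbf P\big)=O(\vartheta\epsilon^2).\qquad∎$$

*End of the proof of the Theorem.* Localise $Q(w)-\Omega\Lambda$ with cutoffs that vary on $[\rho/64,\rho/32]$. The error is $O(\rho^{-2}\epsilon^2)$. Proposition 5 applies to the inner piece. On the outer piece the potentials are negligible and $\Omega N$ is small, so the form exceeds half the squared $H^1$ norm.

Conservation of power gives $|\langle w,\Phi\rangle|\le C_R\epsilon+o(\epsilon)$. The other products $\langle w,\varphi_i\rangle$ are $O(\epsilon^2)$. Conservation of $S$ gives $Q(w)\le C_R\epsilon^2+o(\epsilon^2)$, and $|\Lambda(0)|\le C_R\epsilon^2$. With Proposition 9 we obtain, on $[0,T]$,
$$c_R\|w\|_{H^1}^2+\tfrac14\|w\|^2_{L^2(r\ge\rho/32)}\le C_R\epsilon^2+C_1\Omega N\mathcal E^2+o(\epsilon^2),$$
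where $c_R$ and $C_R$ do not depend on $K$.

Since $C_1$ is absolute and $\Omega N\le R^{-1/8}$, we may assume $C_1\Omega N\le1/8$. Taking the supremum over $z$ first bounds $\mathcal E$, and then gives
$$\|w\|_{H^1}^2\le C_R'\epsilon^2+o(\epsilon^2)$$
with $C_R'$ independent of $K$. Choose $K^2=4C_R'$ and then $\epsilon$ small. This improves (17), so by continuity (17) holds with $T=\epsilon^{-p}$. Undoing the boost gives (5). ∎

The Theorem settles two points left by the eigenvalue computations. Sufficiently close to $\kappa=3/16$, the exponentially small instability discussed in [3] is absent. So is the instability reported there for $s=3$, in agreement with [4]. The threshold $\kappa_0$ is not explicit and depends on $p$, so the Theorem does not confirm the numerical widths of the windows.

The restriction $p<4$ enters through the condition $\vartheta\to0$. The ring can recoil by $\epsilon^2z$, the slowest radiation spreads over $z^{1/2}$, and these lengths meet at $z\sim\epsilon^{-4}$. We do not claim that this exponent is optimal. In view of [8,9], however, stability at all distances should not be expected for general perturbations.

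To sum up, broad CQ rings of every spin are stable in the full nonlinear equation, against all small finite-energy perturbations, over distances approaching the inverse fourth power of the perturbation size. Their exact lifetime remains an open question.
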